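\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathcal{N}}

\title[Nodal domains on polygons]{Lower bounds for the number of nodal domains on rectangles, triangles and generic convex polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\N(u)$ be the number of nodal domains of a Laplace eigenfunction $u$ with eigenvalue $\lambda^2$. Stern showed in 1925 that the square has Dirichlet eigenfunctions with $\N(u)=2$ and arbitrarily large $\lambda$. We prove that this has no Neumann analogue: every Neumann eigenfunction of a rectangle has $\N(u)\geqslant\lambda^{1-o(1)}$, and the exponent is optimal. We also prove that $\N(u)\to\infty$ along the entire Neumann spectrum of every triangle and of almost every convex polygon, and along the entire Dirichlet spectrum of an open set of triangles. No ergodicity is assumed.
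\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $u$ be a real eigenfunction of a bounded domain $\Omega\subset\R^2$, so that $-\Delta u=\lambda^2u$, and let $\N(u)$ be the number of components of $\{u\neq0\}$. Courant's theorem bounds $\N(u)$ from above. There is no general growing lower bound, since Stern found Dirichlet eigenfunctions of the square with $\N(u)=2$ and arbitrarily large $\lambda$ (see \cite{BH}). We study the corresponding question for a free membrane.

\begin{prob}\label{prob}
Can Neumann eigenfunctions of arbitrarily large eigenvalue have a bounded number of nodal domains when $\Omega$ is a square? What if $\Omega$ is a triangle, or another convex polygon?
\end{prob}

As far as we know, the question for the square originates with Hoffmann-Ostenhof and with Helffer and Persson Sundqvist \cite{HPS}. Its extension to other polygons strengthens Hoffmann-Ostenhof's question \cite{HO1} of whether there is always at least one sequence of eigenfunctions with $\N(u)\to\infty$. Hoffmann-Ostenhof \cite{HO2} proved that a non-constant Neumann eigenfunction of a rectangle has at least one zero on the boundary. Nigam, Siudeja and Young \cite{NSY} proved that on an equilateral triangle it changes sign on the boundary.

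Beyond separation of variables, the results giving $\N(u)\to\infty$ that we know of rely on ergodicity or on arithmetic. Following work of Ghosh, Reznikov and Sarnak \cite{GRS} on Maass forms, Jung and Zelditch \cite{JZ} and Hezari \cite{He} treated ergodic billiards, and obtained the conclusion along a subsequence of density one. Jang and Jung \cite{JJ} reached the full sequence of Hecke--Maass forms for arithmetic triangle groups by using quantum unique ergodicity. Neither hypothesis is known for a general Euclidean triangle.

Our first theorem settles Problem \ref{prob} for the square.

\begin{theorem}\label{rect}
Let $u$ be a Neumann eigenfunction of $(0,A)\times(0,B)$ whose eigenvalue $\lambda^2>0$ has multiplicity $M$. Then
\[\N(u)\geqslant\frac{\min(A,B)\,\lambda}{16\pi M^2}.\]
In particular, $\N(u)\geqslant\lambda^{1-o(1)}$ on every fixed rectangle.
\end{theorem}

The eigenfunctions $\cos\lambda x$ show that the exponent $1$ is optimal. Our main theorem concerns domains whose eigenfunctions are in general not explicit.

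\begin{theorem}\label{main}
For every triangle, and for Lebesgue almost every convex $m$-gon for each $m\geqslant4$, the Neumann eigenfunctions satisfy $\N(u)\to\infty$ as $\lambda\to\infty$.
\end{theorem}

The limit is over all eigenfunctions: no basis is chosen and no subsequence is discarded. The proof also gives a result with Stern's boundary condition.

\begin{theorem}\label{dir}
Let $\Omega$ be an obtuse triangle whose two other angles are less than $\pi/3$, or a right triangle which is not isosceles. Then its Dirichlet eigenfunctions satisfy $\N(u)\to\infty$ as $\lambda\to\infty$.
\end{theorem}

Theorems \ref{main} and \ref{dir} are proved by compactness and give no rate. We leave Problem \ref{prob} open for a null set of polygons, which includes the non-rectangular polygons with two parallel sides.

\section{Notation, prerequisites and organisation of the paper}
We write $X\ll Y$ for $|X|\leqslant CY$ with $C$ independent of $\lambda$. We put $\hat f(\xi)=\int f(s)e^{-i\xi s}\,ds$, and $\psi(D)$ is the Fourier multiplier with symbol $\psi$. Weak convergence in $L^2$ is denoted by $\rightharpoonup$, and $v^\perp$ is the rotation of $v$ by $\pi/2$.

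From now on $\Omega$ is a convex polygon with closed sides $S_1,\dots,S_m$, outward unit normals $n_j$ and tangents $\tau_j=n_j^\perp$. The line containing $S_j$ is parametrised by $x_j(s)=h_jn_j+s\tau_j$, and $\pi_j$ is the orthogonal projection onto it. We set $c_{jk}=-n_j\cdot n_k$. We call $\Omega$ \emph{oblique} if no two sides are parallel or perpendicular.

For a Neumann eigenfunction put $b=1$ and $f=u|_{\partial\Omega}$. For a Dirichlet eigenfunction put $b=0$ and $f=\partial_nu$. Let $f_j(s)=f(x_j(s))$ if $x_j(s)\in S_j$, and $f_j(s)=0$ otherwise. By convexity $u\in H^2(\Omega)$, and $\|w\|_{H^2}\ll\|\Delta w\|_2$ for $w\in H^2\cap H_0^1$; see \cite[Chapter 3]{Gr}. Reflection extends $u$ analytically across each open side. Its Cauchy data cannot both vanish there, so $f_j\not\equiv0$.

Green's formula for $u$ and a plane wave gives the `global relation' of \cite{Fo}: for $\theta\in\mathbf C^2$ with $\theta\cdot\theta=1$,
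\begin{equation}\label{global}
\sum_jG_j(\theta)=0,\qquad G_j(\theta)=\lambda^{1/2}(\theta\cdot n_j)^b\int_{S_j}f(x)e^{-i\lambda\theta\cdot x}\,ds.
\end{equation}
As in \cite{GRS,JZ}, we obtain nodal domains from sign changes.

\begin{lemma}\label{top}
Each $f_j$ changes sign at most $2\N(u)-2$ times.
\end{lemma}
\begin{proof}
Take points in order along the open side at which $f$ alternates in sign, and label each by the adjacent nodal domain. Consecutive labels differ. By the Jordan curve theorem there is no subsequence $U,V,U,V$ with $U\ne V$. A word with these two properties on $\N$ letters has length at most $2\N-1$ \cite{DS}.
\end{proof}

Our strategy is taken from Bedert's work \cite{Be} on Littlewood's problem about zeros of cosine polynomials. If a function changes sign only $d$ times, its $L^1$ norm is a signed sum of $d+1$ of its integrals over intervals. Bedert plays this upper bound against a lower bound for the $L^1$ norm which is forced by the Fourier coefficients, after first proving a structure theorem. We make the same comparison locally along $\partial\Omega$. If $f$ has few sign changes, then its local $L^1$ norm is the modulus of its local mean. By \eqref{global}, that mean reappears at the far end of the normal as a Fourier coefficient of non-zero frequency. This forces a strictly larger local $L^1$ norm at the far end, and such growth cannot continue indefinitely.

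The place of the Littlewood $L^1$ inequality in \cite{Be} is taken by the following classical result.

\begin{theorem}[Fej\'er \cite{Fe}]\label{fejer}
If $\sum_{|r|\leqslant N}c_re^{irt}\geqslant0$ for all real $t$, then $|c_1|\leqslant c_0\cos\frac{\pi}{N+2}$.
\end{theorem}

Positivity has been combined with compactness to count sign changes before, in \cite{Be2} for Littlewood polynomials and in \cite{JJ} for eigenfunctions. For $0<|\xi|<1$ we write
\[\kappa(\xi)=\cos\frac{\pi}{\lfloor1/|\xi|\rfloor+2}<1.\]
A sequence of eigenfunctions with a common boundary condition is \emph{quiet} if $\lambda\to\infty$, $\|f\|_{L^2(\partial\Omega)}=1$, and every $f_j$ changes sign at most $d$ times, for a fixed $d$. Limits are taken along the sequence, and we pass to subsequences freely.

Section \ref{s3} carries out the $L^1$ comparison for quiet sequences with two structural properties, and Section \ref{s4} proves those properties. Section \ref{s5} studies the iteration along normals. The theorems are deduced in Section \ref{s6}.

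\section{$L^1$ bounds for structured boundary values}\label{s3}
The aim of this section is the following statement.

\begin{proposition}\label{measures}
Let $\Omega$ be oblique. Suppose that there is a quiet sequence such that, for every $j$,
\begin{align}
\|f_j\|_{H^{1/4}(\R)}&\ll\lambda^{1/4},\label{A}\\
\sup_s\int_s^{s+1/\lambda}f_j^2&\to0.\label{B}
\end{align}
Then there are positive measures $\rho_j$ on $S_j$, of total mass $1$, such that for all Borel sets $E\subset S_j$,
\begin{equation}\label{sub}
\rho_j(E)\leqslant\sum_{k:\,c_{jk}>0}q_{jk}c_{jk}\,\rho_k(S_k\cap\pi_j^{-1}E),\qquad q_{jk}=\kappa(n_j\cdot\tau_k)^2c_{jk}^{2b-2}.
\end{equation}
\end{proposition}

Let $\nu_j$ be a semiclassical defect measure of $f_j$ \cite[Chapter 5]{Zw}. It is a positive measure on $\R^2$ such that, for $a\in C_c^\infty(\R^2)$,
\begin{equation}\label{defect}
\frac{\lambda}{2\pi}\iiint a(t,\xi)e^{i\lambda\xi(s-t)}f_j(s)f_j(t)\,d\xi\,dt\,ds\to\int a\,d\nu_j.
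\end{equation}
On the left one may replace $a$ by symbols converging to it in $C_c^\infty$. By uniform approximation we also have
\begin{equation}\label{defect2}
\int\chi\,|\psi(D/\lambda)f_j|^2\,ds\to\int\chi(s)|\psi(\xi)|^2\,d\nu_j\qquad(\chi,\psi\in C_c(\R)).
\end{equation}
The measure $\nu_j$ lives where $x_j(s)\in S_j$. By \eqref{A} no mass escapes to $|\xi|=\infty$, so $\sum_j\nu_j(\R^2)=1$. By \eqref{B} and Cauchy--Schwarz,
\[\varepsilon_\lambda:=\sup_{j,s}\lambda^{1/2}\int_s^{s+1/\lambda}|f_j|\to0.\]

\begin{lemma}\label{support}
Each $\nu_j$ is supported in $|\xi|\leqslant1$.
\end{lemma}
\begin{proof}
Choose coordinates $(y_1,y_2)$ with $S_j\subset\{y_2=0\}$ and $\Omega\subset\{y_2>0\}$. Apply \eqref{global} with $\theta=(\xi,-i\sqrt{\xi^2-1})$. Uniformly on a compact subset of $\{|\xi|>1\}$ we get, for some $c>0$,
\[\lambda^{1/2}|\hat f_j(\lambda\xi)|\ll\lambda^{1/2}\sum_{k\neq j}\int_{S_k}|f|e^{-c\lambda y_2}\,ds\ll\varepsilon_\lambda.\]
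The claim follows from Plancherel's theorem and \eqref{defect2}.
\end{proof}

Put $\Psi(\eta)=\max(1-|\eta|,0)^2$. For $\delta>0$ and $\xi\in\R$, define a measure on $\R$ by
\[\int\chi\,d\rho_j^{\xi,\delta}=\int\chi(s)\,\Psi\Big(\frac{\xi'-\xi}{\delta}\Big)\,d\nu_j(s,\xi').\]

\begin{lemma}\label{L1}
We always have $\rho_j^{\xi,\delta}\leqslant\rho_j^{0,\delta}$. If $0<|\xi|<1$ and $\delta$ is small in terms of $\xi$, then $\rho_j^{\xi,\delta}\leqslant\kappa(\xi)^2\rho_j^{0,\delta}$.
\end{lemma}
\begin{proof}
Let $w\geqslant0$ be the Fej\'er kernel on $\R$, so that $\hat w=\sqrt\Psi$, and put
\[V(s,\xi)=\lambda\delta\int f_j(t)e^{i\lambda\xi(s-t)}w(\lambda\delta(s-t))\,dt.\]
By \eqref{defect2}, $|V(s,\xi)|^2ds\to d\rho_j^{\xi,\delta}$ vaguely. Define $V^*$ in the same way with $|f_j|$ in place of $f_j$. Thus $V^*(s,0)$ is a local $L^1$ norm.

Write $|f_j|=\sigma f_j$, where $\sigma:\R\to\{\pm1\}$ has at most $d$ jumps. Let $E_R$ be the set of points within $R/\lambda$ of a jump. If $\sigma(s)\neq\sigma(t)$, then $t\in E_R$ or $|s-t|>R/\lambda$. Young's inequality therefore gives
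\[\|V^*(\cdot,\xi)-\sigma V(\cdot,\xi)\|_2\leqslant2\|f_j\|_{L^2(E_R)}+2\int_{|t|>R\delta}w.\]
Let $\lambda\to\infty$, using \eqref{B}, and then $R\to\infty$. We find that $|V^*(s,\xi)|^2ds$ also tends to $d\rho_j^{\xi,\delta}$. Since $|V^*(s,\xi)|\leqslant V^*(s,0)$, the first claim follows.

Now let $N=\lfloor1/|\xi|\rfloor$ and $\kappa'>\kappa(\xi)$. There is a $C$ such that the Fourier coefficients of every finite positive measure on the circle satisfy
\begin{equation}\label{stable}
|c_1|\leqslant\kappa'c_0+C\sum_{N<r\leqslant C}|c_r|.
\end{equation}
Otherwise, probability measures violating this for $C=1,2,\dots$ would have a weak limit point contradicting Theorem \ref{fejer}. For each $s$ we may apply \eqref{stable} to $c_r=V^*(s,r\xi)$. If $\delta<(N+1)|\xi|-1$, the terms with $r>N$ tend to zero in $L^2_{\rm loc}$ by Lemma \ref{support}. Hence $\rho_j^{\xi,\delta}\leqslant\kappa'^2\rho_j^{0,\delta}$, and we let $\kappa'\to\kappa(\xi)$.
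\end{proof}

We next transport mass from one side to the others. Fix $j$, and let $I\subset S^1$ be a small open arc about $n_j$ on whose closure no $\theta\cdot n_k$ vanishes. Let $K_\pm=\{k:\pm n_j\cdot n_k>0\}$. For $a\in C_c(I\times\R)$ put
\[\Phi_k(a)=\int a\big(\theta,\theta^\perp\cdot x_k(s)\big)\,|\theta\cdot n_k|^{2b-1}\,d\nu_k(s,\xi),\]
where $\theta\in I$ is determined by $\theta\cdot\tau_k=\xi$, and the integrand is zero if there is no such $\theta$.

\begin{lemma}\label{flux}
We have $\sum_{k\in K_+}\Phi_k=\sum_{k\in K_-}\Phi_k$.
\end{lemma}
\begin{proof}
Fix $\alpha\in C_c^\infty(I)$ and $t\in\R$. Let $\theta_t$ be the rotation of $\theta$ by the angle $t/\lambda$, and put
\[B_{kl}=\int\alpha(\theta)G_k(\theta_t)\overline{G_l(\theta)}\,d\theta.\]
By \eqref{global}, $\sum_{k,l\in K_+}B_{kl}=\sum_{k,l\in K_-}B_{kl}$. Note that $\lambda(\theta_t-\theta)\to t\theta^\perp$ together with all derivatives in $\theta$.

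The sides in either class form a connected arc of $\partial\Omega$. Along this arc $\theta^\perp\cdot x$ has derivative $\theta\cdot n_k$, which has one sign and is bounded away from zero. So $|\theta^\perp\cdot(x-y)|\gg|x-y|$ for $x,y$ in the arc. For $k,l$ in the same class, integration by parts in $\theta$ gives
\[B_{kl}\ll\int_{S_k}\int_{S_l}\frac{\lambda|f(x)f(y)|}{(1+\lambda|x-y|)^3}.\]
For disjoint sides this is $O(\lambda^{-2})$. For distinct adjacent sides, cutting both into pieces of length $1/\lambda$ bounds it by $O\big(\varepsilon_\lambda^2\sum_{r,r'\geqslant0}(1+r+r')^{-3}\big)=o(1)$.

On the diagonal, the substitution $\xi=\theta\cdot\tau_k$ and \eqref{defect} give $B_{kk}\to2\pi\Phi_k(a)$ for $a(\theta,p)=\alpha(\theta)e^{-itp}$. The measures $\Phi_k$ have bounded support in $p$, so these test functions determine them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{measures}]
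Let $M(\delta)=\sum_j\rho_j^{0,\delta}(\R)$. Some $\rho_j^{\xi,\delta}$ is non-zero, so $M(\delta)>0$ by Lemma \ref{L1}. Fix $j$ and a non-negative $\chi\in C_c(\R)$, and take
\[a(\theta,p)=\Psi(\theta\cdot\tau_j/\delta)\chi(p)\]
with $\delta$ small. Since $j\in K_+$, Lemma \ref{flux} gives $\Phi_j(a)\leqslant\sum_{k\in K_-}\Phi_k(a)$.

For $k\in K_-$ we have $|\tau_j\cdot\tau_k|=c_{jk}<1$. Hence $|\theta\cdot\tau_k-n_j\cdot\tau_k|\leqslant|\theta\cdot\tau_j|$ for $\theta$ near $n_j$, and so
\[\Psi(\theta\cdot\tau_j/\delta)\leqslant\Psi\big((\theta\cdot\tau_k-n_j\cdot\tau_k)/\delta\big).\]
In all the other factors we may replace $\theta$ by $n_j$. By uniform continuity and the first part of Lemma \ref{L1}, this costs $o(M(\delta))$ as $\delta\to0$. The second part of that lemma now gives
\[\int\chi\,d\rho_j^{0,\delta}\leqslant\sum_{k\in K_-}q_{jk}c_{jk}\int\chi(\tau_j\cdot x_k(s))\,d\rho_k^{0,\delta}(s)+o(M(\delta)).\]
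Take weak limits of the measures $\rho_k^{0,\delta}/M(\delta)$ along a sequence $\delta\to0$, and transfer them to $S_k$ by $x_k$. They have total mass $1$ and satisfy \eqref{sub}.
\end{proof}

\section{Structural results for eigenfunctions with few sign changes}\label{s4}
Here we show that the hypotheses \eqref{A} and \eqref{B} hold automatically.

\begin{proposition}\label{structure}
Every quiet sequence on an oblique polygon satisfies \eqref{A} and \eqref{B}.
\end{proposition}

We need three lemmas. The Dirichlet half of the first adapts a differential inequality of Hassell and Tao \cite{HT}.

\begin{lemma}\label{tight}
The bound \eqref{A} holds.
\end{lemma}
\begin{proof}
Extension by zero is bounded on $H^{1/4}$. By interpolation it is therefore enough to prove $\|f\|_{H^r(S_j)}\ll\lambda^r$ for $r=1$ or for $r=1/2$.

In the Neumann case take the origin inside $\Omega$, so that all $h_j>0$. The field $x(\lambda^2u^2-|\nabla u|^2)+2(x\cdot\nabla u)\nabla u$ has divergence $2\lambda^2u^2$. This gives Rellich's inequality $\sum_jh_j\int_{S_j}(\lambda^2f^2-f'^2)\geqslant0$, which is the case $r=1$.

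In the Dirichlet case use the coordinates of Lemma \ref{support}. The field $X=e_2(\lambda^2u^2-|\nabla u|^2)+2\partial_2u\nabla u$ has divergence zero, and $|X\cdot n|\leqslant f^2$ on $\partial\Omega$. Hence $\int_{y_2=t}X\cdot e_2\leqslant1$. Put $L(t)=(\int_{y_2=t}u^2)^{1/2}$. Green's formula and Cauchy--Schwarz give, almost everywhere on $\{L>0\}$,
\[(L^2)''=2\int_{y_2=t}(|\nabla u|^2-\lambda^2u^2)\geqslant4\int_{y_2=t}(\partial_2u)^2-2\geqslant4L'^2-2.\]
That is, $LL''\geqslant L'^2-1$. If $L'$ ever exceeded $1$ it would remain above $1$, which is impossible since $L$ vanishes at the top of $\Omega$. So $L(t)\leqslant t$.

Thus $u$ has $L^2$ norm $O(\lambda^{-3/2})$ on $\{y_2<2/\lambda\}$. By Caccioppoli's inequality, $\nabla u$ has norm $O(\lambda^{-1/2})$ on $\{y_2<1/\lambda\}$. Let $w=\chi(\lambda y_2)u$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. Then $\|w\|_{H^2}\ll\|\Delta w\|_2\ll\lambda^{1/2}$, and the trace theorem gives the case $r=1/2$.
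\end{proof}

The second lemma is a form of the companion polynomial argument used in \cite{Sa,Be}.

\begin{lemma}\label{gap}
Let $\phi\in L^2(\R)$ be real, and suppose that $Q\phi\geqslant0$ for a non-zero real polynomial $Q$. If $\hat\phi$ vanishes near $0$, then $\phi=0$.
\end{lemma}
\begin{proof}
Let $\psi\ne0$ be a real Schwartz function with $\hat\psi$ supported sufficiently close to $0$. Then $\int\phi Q\psi^2=0$ by Plancherel's theorem. The integrand is non-negative and $Q\psi^2$ has only isolated zeros.
\end{proof}

The third lemma says that $u$ contains no cylindrical wave centred at the boundary. The reason is that the reflections of such a wave would be orthogonal and would all have the same energy. This is the non-recurrence principle behind the sup-norm bounds of Sogge and Zelditch \cite{SZ}. The relation \eqref{global} lets us use it at corners as well.

\begin{lemma}\label{billiard}
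Let $z_\lambda\in\R^2$ tend to $z\in\partial\Omega$. Then the functions $G_k$ are bounded in $L^2(S^1)$, and
\[e^{i\lambda\theta\cdot z_\lambda}\sum_{k:\,z\in S_k}G_k(\theta)\rightharpoonup0.\]
\end{lemma}
\begin{proof}
Plancherel's theorem bounds $G_k$ in $L^2$ away from $\pm\tau_k$. Near these two directions we use \eqref{global} and the absence of parallel sides.

Let $r_k$ be the reflection in the line of $S_k$, and let $\Gamma$ be the countable group that these reflections generate. Write $\gamma'$ for the linear part of $\gamma\in\Gamma$. By a diagonal argument we may assume that $e^{i\lambda\theta\cdot\gamma z_\lambda}G_k\rightharpoonup g_{k,\gamma}$ for all $k$ and $\gamma$. We must show that $g=\sum_{k:z\in S_k}g_{k,\mathrm{id}}$ vanishes. For almost every $\theta$ we have:
\begin{itemize}
\item[(i)] $\sum_kg_{k,\gamma}(\theta)=0$;
\item[(ii)] $g_{k,r_k\gamma}(r_k'\theta)=(-1)^bg_{k,\gamma}(\theta)$;
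\item[(iii)] $g_{k,\gamma}(\theta)=0$ if the line $\gamma z+\R\theta$ misses $S_k$.
\end{itemize}
Here (i) comes from \eqref{global}, and (ii) holds because $r_k$ fixes $S_k$. For (iii), test against a smooth function compactly supported in the open set of such $\theta$. For $x\in S_k$, the phase $\theta\cdot(\gamma z_\lambda-x)$ is uniformly non-stationary on the support.

Let $\Theta$ be the set of directions pointing from $z$ into $\Omega$. By (i) and (iii), $g$ vanishes outside $\Theta\cup-\Theta$. Also $|g(-\theta)|=|g(\theta)|$, since $f$ is real. For all but countably many $\theta\in\Theta$, the billiard trajectory leaving $z$ in direction $\theta$ never meets a vertex. Let it hit the sides $k_1,k_2,\dots$, and put $\gamma_1=\mathrm{id}$ and $\gamma_{l+1}=r_{k_l}\gamma_l$. Its $l$th segment lies on $\gamma_l(z+\R\theta)$. For $l\geqslant2$ this line meets only the sides $k_{l-1}$ and $k_l$. Induction using (i)--(iii) gives
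\[|g_{k_l,\gamma_l}(\gamma_l'\theta)|=|g(\theta)|\qquad(l\geqslant1).\]

For a word $\omega=(k_1,\dots,k_l)$, let $\Theta_\omega$ be the set of directions with this initial itinerary, and put
\[\psi_\omega(\theta)=\mathbf 1_{\gamma_l'\Theta_\omega}(\theta)\,g_{k_l,\gamma_l}(\theta)\,e^{-i\lambda\theta\cdot\gamma_lz_\lambda}.\]
Then $\langle G_{k_l},\psi_\omega\rangle\to\|\psi_\omega\|_2^2=\int_{\Theta_\omega}|g|^2$.

We claim that $\langle\psi_\omega,\psi_{\tilde\omega}\rangle\to0$ for distinct words with the same last letter. If their centres $\gamma_lz$ differ, this holds because the Fourier transform of an integrable density on $S^1$ vanishes at infinity. If the centres agree, then the sets $\gamma_l'\Theta_\omega$ are disjoint. Indeed, the centre, the final direction and the final side determine the endpoint $y$ of the trajectory and its length $|y-\gamma_lz|$. Running the trajectory backwards then recovers the word.

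Bessel's inequality, applied for each last letter to the words of length at most $K$, yields
\[K\int_\Theta|g|^2\leqslant\sum_k\sup_\lambda\|G_k\|_2^2.\]
As $K$ is arbitrary, $g=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
It remains to prove \eqref{B}. Suppose that it fails. Then for some $j$ there are points $z_\lambda=x_j(s_\lambda)\in S_j$, tending to a point $z$, such that
\[\phi_\lambda(t)=\lambda^{-1/2}f_j(s_\lambda+t/\lambda)\]
has $L^2[-1,1]$ norm bounded below. By Lemma \ref{tight}, $\phi_\lambda$ is bounded in $H^{1/4}(\R)$. We may therefore assume that it converges, weakly and in $L^2_{\rm loc}$, to some $\phi\neq0$.

There are non-zero real polynomials $Q_\lambda$ of degree at most $d$ with $Q_\lambda\phi_\lambda\geqslant0$. Normalising their coefficients and passing to a limit gives $Q\neq0$ with $Q\phi\geqslant0$. By Lemma \ref{gap}, we reach a contradiction once we show that $\hat\phi$ vanishes near $0$. Observe that
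\begin{equation}\label{profile}
e^{i\lambda\theta\cdot z_\lambda}G_j(\theta)\rightharpoonup(\theta\cdot n_j)^b\hat\phi(\theta\cdot\tau_j).
\end{equation}
If $z$ is not a vertex, Lemma \ref{billiard} finishes the proof.

Suppose that $z$ is the common vertex of $S_j$ and $S_l$, with angle $\beta$. After an isometry, $z=0$ and $S_j$ lies along the positive $e_1$-axis, which we use as its parameter. Write $F\equiv F'$ if $e^{i\lambda\theta\cdot y_\lambda}(F-F')\rightharpoonup0$ whenever $y_\lambda\to0$. This relation is preserved by composition with orthogonal maps. Lemma \ref{billiard} gives $G_j\equiv-G_l$, and $G_k\circ r_k=(-1)^bG_k$ for $k=j,l$. Hence
\begin{equation}\label{rot}
G_j\circ R^k\equiv G_j\qquad(k\in\Z),
\end{equation}
where $R=r_jr_l$ is a rotation by $\pm2\beta$. There are two cases.

\emph{Case 1: $\lambda s_\lambda\to\infty$.} Choose $k$ so that $e=R^{-k}e_1$ satisfies $e\cdot e_1<0$. For $\theta$ near $e_2$ and $s\geqslant0$, the phase $\theta\cdot(s_\lambda e_1-se)$ has angular derivative of modulus $\gg s_\lambda+s$. If $\alpha$ is smooth and supported near $e_2$, one integration by parts gives
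\[\int\alpha(\theta)e^{i\lambda\theta\cdot z_\lambda}G_j(R^k\theta)\,d\theta\ll\lambda^{1/2}\int_0^\infty\frac{|f_j(s)|\,ds}{\lambda(s_\lambda+s)}\ll(\lambda s_\lambda)^{-1/2}\to0.\]
By \eqref{profile} and \eqref{rot}, $\hat\phi$ vanishes near $0$.

\emph{Case 2: $\lambda s_\lambda$ is bounded.} Translating $\phi$, we may take $s_\lambda=0$, so that $\phi$ is supported in $[0,\infty)$. By \eqref{profile} and \eqref{rot}, the function
\[g(\vartheta)=(\sin\vartheta)^b\hat\phi(\cos\vartheta)\]
has periods $2\beta$ and $2\pi$. Since $\beta\neq\pi/2$, it has a period $p\in(0,\pi)$.

Now $\hat\phi$ belongs to the Hardy space $H^2$ of the lower half-plane, where $\hat\phi(\zeta)\ll|\operatorname{Im}\zeta|^{-1/2}$. So $g$ extends holomorphically to the half-strip $0<\operatorname{Re}\vartheta<\pi$, $\operatorname{Im}\vartheta>0$. It takes its boundary values non-tangentially almost everywhere and in $L^2_{\rm loc}$. By boundary uniqueness, the extension still satisfies $g(\vartheta+p)=g(\vartheta)$ wherever both sides are defined.

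Let $J\subset(0,\pi)$ be a closed interval of length $p$. Shifting the contour gives, for $r\in\Z$ and $t\geqslant1$,
\[\int_Jg(\vartheta)e^{-2\pi ir\vartheta/p}\,d\vartheta=\int_{J+it}g(\vartheta)e^{-2\pi ir\vartheta/p}\,d\vartheta\ll e^{(b-1/2+2\pi r/p)t}.\]
Thus the Fourier coefficients of $g$ vanish for $r<0$, and also for $r=0$ when $b=0$. Since $g$ is even for $b=0$ and odd for $b=1$, they all vanish. Hence $\hat\phi=0$ on $(-1,1)$.
\end{proof}

\section{Chains of normals}\label{s5}
Let $\Omega$ be oblique. A \emph{step} goes from a pair $(j,x)$ with $x\in S_j$ to a pair $(k,y)$ with $c_{jk}>0$, $y\in S_k$ and $\pi_jy=x$. Its weight is $c_{jk}<1$. A \emph{chain} is a sequence of consecutive steps, and its weight is the product of their weights.

The point $y$ is the far end of the normal at $x$, so it is determined by $(j,x)$. The index $k$ is determined too, unless $y$ is a vertex, where there may be two choices. This is the `slap map' studied in \cite{DDDG}, with both branches retained at the vertices. We call $\Omega$ \emph{tame} if it is oblique and there is a $W$ such that, for every $K$ and every starting pair, the chains of $K$ steps have total weight at most $W$.

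\begin{proposition}\label{max}
Let $\Omega$ be tame, and suppose that $q_{jk}<1$ whenever there is a step from $S_j$ to $S_k$. Then finite positive measures $\rho_j$ satisfying \eqref{sub} are all zero.
\end{proposition}
\begin{proof}
Let $q<1$ bound these $q_{jk}$, and fix $K$ with $q^K(W+1)<1$. For a word $\omega=(j_0,\dots,j_K)$, let $D_\omega\subset S_{j_0}$ be the set of starting points of chains with this itinerary. We discard the words for which it is empty. Then $D_\omega$ is a closed segment or a point. If $c_\omega$ is the weight of these chains, the endpoint map $T_\omega:D_\omega\to S_{j_K}$ is affine and multiplies lengths by $1/c_\omega$. Only finitely many starting points reach a vertex within $K$ steps, so the segments $D_\omega$ have disjoint interiors. Iterating \eqref{sub} gives
\[\rho_j(E)\leqslant q^K\sum_{\omega:\,j_0=j}c_\omega\,\rho_{j_K}(T_\omega(E\cap D_\omega)).\]

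Choose $\ell>0$ smaller than the distance between any two distinct endpoints of the $D_\omega$. Let $H$ be the supremum of $\rho_j(E)$ over all $j$ and all segments $E\subset S_j$ of length at most $\ell$. Such an $E$ contains at most one endpoint, so all the $D_\omega\subset S_j$ that meet it have a common point. Their weights therefore sum to at most $W$. Also, $T_\omega(E\cap D_\omega)$ is covered by at most $1+|E\cap D_\omega|/(c_\omega\ell)$ segments of length at most $\ell$. We conclude that $H\leqslant q^K(W+1)H$, so $H=0$.
\end{proof}

To prove that obtuse triangles are tame we use the next lemma. Its proof follows the usual renormalisation scheme for Lorenz maps (compare \cite{Gl}).

\begin{lemma}\label{lorenz}
Let $T_1(x)=s_1x+a_1$ and $T_2(x)=s_2x-a_2$, where $s_i>1$ and $a_i>0$. Iterate by applying $T_1$ at negative points and $T_2$ at positive points. Suppose that, for $i=1,2$, the orbit which leaves $0$ by $T_i$ returns to $0$. Let $\Lambda_i$ be the product of the slopes up to its first return. Then $1/\Lambda_1+1/\Lambda_2\leqslant1$.
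\end{lemma}
\begin{proof}
We induct on the sum of the two return times. Put $s=s_1s_2$, so that $\Lambda_1,\Lambda_2\geqslant s$. Write
\[T_2T_1(x)=sx+P,\qquad T_1T_2(x)=sx+Q.\]
Here $P=s_2a_1-a_2$ and $Q=a_1-s_1a_2$, so $Q<P$. Since the orbits return, $P<a_1$ and $Q>-a_2$. Hence both orbits stay in $[-a_2,a_1]$.

If $Q>0$, every application of $T_1$ is followed by $T_2$. We then apply the induction hypothesis to the pair $(T_2T_1,T_2)$, which has the same $\Lambda_i$ and a smaller sum of return times. The case $P<0$ is symmetric. So assume $Q\leqslant0\leqslant P$, and put $p_-=-P/(s-1)$ and $p_+=-Q/(s-1)$. Then $T_1p_-=p_+$ and $T_2p_+=p_-$.

Suppose that $P>p_+$. After two steps the first orbit is at $y_0=P$. It then follows the increasing sequence $y_{r+1}=sy_r+Q$, two steps at a time, until the first $r$ with $s_2y_r\geqslant a_2$. It does not meet $0$ in the meantime. We have $y_r\leqslant s^rP$, and $Q\leqslant0$ gives $P\leqslant(s-1)a_2$. Thus
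\[\Lambda_1\geqslant s^{r+1}s_2\geqslant sa_2/P\geqslant s/(s-1).\]
Together with $\Lambda_2\geqslant s$, this proves the claim. The case $Q<p_-$ is symmetric.

Finally, suppose that $p_-\leqslant Q$ and $P\leqslant p_+$. This forces $Q<0<P$. The map $T_1$ is positive on $[p_-,0]$ and $T_2$ is negative on $[0,p_+]$, and the next step returns to $[p_-,p_+]$. So the induction hypothesis applies to $(T_2T_1,T_1T_2)$.
\end{proof}

\begin{proposition}\label{tame}
Every triangle without a right angle is tame. For each $m$, almost every convex $m$-gon is tame.
\end{proposition}
\begin{proof}
A chain which reaches an acute vertex stays there, alternating between the two sides without further branching. Suppose that $\Omega$ is oblique and that no chain leads from an obtuse vertex back to the same vertex. Then each chain encounters at most $m$ branchings, so we can take $W=2^m$. This covers acute triangles.

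We show that it also covers almost every polygon. Write $n_j=(\cos\vartheta_j,\sin\vartheta_j)$ and use $(\vartheta_j,h_j)_{j\leqslant m}$ as coordinates. A step from $x_j(s)$ to $x_k(s')$ satisfies
\[s=h_k\sin(\vartheta_k-\vartheta_j)+s'\cos(\vartheta_k-\vartheta_j).\]
Let $v=S_j\cap S_l$ be obtuse and put $\psi=\vartheta_l-\vartheta_j$. The parameters of $v$ on these two sides are
\[\frac{h_l-h_j\cos\psi}{\sin\psi}\qquad\text{and}\qquad\frac{h_l\cos\psi-h_j}{\sin\psi}.\]
Both have residue $h_l-h_j$ at $\psi=0$. A chain from $v$ to $v$ gives an equation $s=F+Cs'$. Here $s$ and $s'$ are among these two parameters, $F$ is entire in the coordinates, and $C$ is the product of the cosines along the chain. If the equation held identically, comparing residues would give $C=1$ whenever $\vartheta_j=\vartheta_l$. But $c_{jl}<0$, so the first step goes to a third side $S_k$, and we can make $C$ vanish by varying $\vartheta_k$. Each of the countably many itineraries therefore occurs only on a null set. The non-oblique polygons also form a null set.

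It remains to treat an obtuse triangle. Place its base on the horizontal axis and its apex at $(0,1)$, and let $\beta_1,\beta_2$ be the left and right base angles. Chains alternate between the base and the other sides, and branch only when leaving the base point $0$. Two steps from a base point $x$ give the maps of Lemma \ref{lorenz}, with $s_i=\sec^2\beta_i$ and $a_i=\tan\beta_i$. The weight of such a double step is $1/s_i$.

Let $w_K$ be the total weight of the chains of $K$ double steps from $0$. If both orbits return, at times $k_1$ and $k_2$, then for large $K$
\[w_K=w_{K-k_1}/\Lambda_1+w_{K-k_2}/\Lambda_2.\]
Lemma \ref{lorenz} shows that $w_K$ is bounded. If an orbit does not return, its term is replaced by a number at most $1$, and $w_K$ is again bounded. From any other starting pair there is only one chain until $0$ is reached. A final single step at most doubles the total weight.
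\end{proof}

\section{Proofs of the main theorems}\label{s6}
On a rectangle the boundary values are cosine polynomials, and the two $L^1$ bounds can be compared directly.

\begin{proof}[Proof of Theorem \ref{rect}]
Write $u=\sum a_{\xi,\eta}\cos\xi x\cos\eta y$. The sum is over the $M$ pairs of non-negative $\xi\in\frac\pi A\Z$ and $\eta\in\frac\pi B\Z$ with $\xi^2+\eta^2=\lambda^2$. Put
\[p_1(x)=u(x,0)\,u(x+\pi/\lambda,0),\qquad p_2(y)=u(0,y)\,u(0,y+\pi/\lambda).\]
We regard $p_1$ as a function on the finite group $\frac\pi\lambda\Z/2A\Z$ if $\lambda\in\frac\pi A\Z$, and on $\R/2A\Z$ otherwise. We treat $p_2$ in the same way with $B$ in place of $A$. Means and norms refer to Haar probability measure.

Each of $\xi,\eta$ determines the other. By orthogonality,
\[\mathbf Ep_1=\sum e_{\xi,\eta}\,a_{\xi,\eta}^2\cos\frac{\pi\xi}\lambda,\qquad\mathbf Ep_2=\sum e_{\xi,\eta}\,a_{\xi,\eta}^2\cos\frac{\pi\eta}\lambda,\]
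where $e_{\xi,\eta}=1$ if $\xi\eta=0$ and $e_{\xi,\eta}=1/2$ otherwise. The finite group is used so that the frequency $\lambda$ has the same weight as the frequency $0$. The sum of the two cosines is zero if $\xi\eta=0$. Otherwise it is negative, because $\lambda-\xi<\eta<\lambda$.

If neither mean is negative, then $u$ is a multiple of $\cos\lambda x\pm\cos\lambda y$. It then vanishes whenever $x-y$ lies in a certain coset of $\frac{2\pi}\lambda\Z$, so $\N(u)\geqslant(A+B)\lambda/2\pi$.

We may therefore assume that $\mathbf Ep_1<0$. Let $d$ be the number of sign changes of $u(x,0)$ in $(0,A)$. There are $2d$ in a period, so $\{p_1<0\}$ has measure at most $\pi d/(A\lambda)$ in either group. Hence
\[\|p_1\|_1\leqslant2\,\mathbf E\max(-p_1,0)\leqslant\frac{2\pi d}{A\lambda}\|p_1\|_\infty.\]
On the other hand, $p_1$ has at most $4M^2$ non-zero Fourier coefficients, so $\|p_1\|_1\geqslant\|p_1\|_\infty/4M^2$. Thus $d\geqslant A\lambda/(8\pi M^2)$, and Lemma \ref{top} gives the stated bound.

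If $A^2/B^2$ is irrational then $M=1$. Otherwise $M$ is at most the number of representations of an integer $O(\lambda^2)$ by a fixed positive binary quadratic form. This is at most $\lambda^{o(1)}$ by the divisor bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ be tame, and suppose that $\N(u)$ is bounded along a sequence of Neumann eigenfunctions with $\lambda\to\infty$. After normalisation the sequence is quiet, by Lemma \ref{top}. Propositions \ref{structure} and \ref{measures} give measures of total mass $1$ satisfying \eqref{sub}. Since $b=1$, we have $q_{jk}=\kappa(n_j\cdot\tau_k)^2<1$. This contradicts Proposition \ref{max}.

By Proposition \ref{tame}, only right triangles remain. Even reflection in a side gives a Neumann eigenfunction of the doubled domain with at most $2\N(u)$ nodal domains. A non-isosceles right triangle doubles across a leg to a triangle without a right angle. An isosceles one doubles across the hypotenuse to a square, where Theorem \ref{rect} applies.
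\end{proof}

\begin{proof}[Proof of Theorem \ref{dir}]
For an obtuse triangle we repeat the preceding argument with $b=0$. Every step has $q_{jk}=\kappa(\sin\beta)^2/\cos^2\beta$, where $\beta$ is one of the two acute angles. With $N=\lfloor1/\sin\beta\rfloor$, we therefore need $\beta<\pi/(N+2)$. For $N=1$ this is our hypothesis. For $N\geqslant2$ we have
\[\beta<\frac\pi2\sin\beta\leqslant\frac\pi{2N}\leqslant\frac\pi{N+2}.\]
For a non-isosceles right triangle, use odd reflection in the shorter leg. This doubles the number of nodal domains and produces an obtuse triangle with two angles less than $\pi/4$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} B. Bedert, \emph{An improved lower bound for a problem of Littlewood on the zeros of cosine polynomials}, arXiv preprint, July 2024.
\bibitem{Be2} B. Bedert, \emph{On the zeros of reciprocal Littlewood polynomials}, arXiv:2312.04454.
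\bibitem{BH} P. B\'erard and B. Helffer, \emph{Dirichlet eigenfunctions of the square membrane: Courant's property, and A. Stern's and \AA. Pleijel's analyses}, in Analysis and Geometry, Springer, 2015.
\bibitem{DS} H. Davenport and A. Schinzel, \emph{A combinatorial problem connected with differential equations}, Amer. J. Math. 87 (1965).
\bibitem{DDDG} G. Del Magno, J. Lopes Dias, P. Duarte and J. P. Gaiv\~ao, \emph{Ergodicity of polygonal slap maps}, Nonlinearity 27 (2014).
\bibitem{Fe} L. Fej\'er, \emph{\"Uber trigonometrische Polynome}, J. Reine Angew. Math. 146 (1916).
\bibitem{Fo} A. S. Fokas, \emph{A Unified Approach to Boundary Value Problems}, SIAM, 2008.
\bibitem{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).
\bibitem{Gl} P. Glendinning, \emph{Topological conjugation of Lorenz maps by $\beta$-transformations}, Math. Proc. Cambridge Philos. Soc. 107 (1990).
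\bibitem{Gr} P. Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.
\bibitem{HT} A. Hassell and T. Tao, \emph{Upper and lower bounds for normal derivatives of Dirichlet eigenfunctions}, Math. Res. Lett. 9 (2002).
\bibitem{HPS} B. Helffer and M. Persson Sundqvist, \emph{Nodal domains in the square---the Neumann case}, Mosc. Math. J. 15 (2015).
\bibitem{He} H. Hezari, \emph{Quantum ergodicity and $L^p$ norms of restrictions of eigenfunctions}, Comm. Math. Phys. 357 (2018).
\bibitem{HO1} T. Hoffmann-Ostenhof, problem section of \emph{Geometric aspects of spectral theory}, Oberwolfach Rep. 9 (2012).
\bibitem{HO2} T. Hoffmann-Ostenhof, \emph{Eigenfunctions for 2-dimensional tori and for rectangles with Neumann boundary conditions}, Mosc. Math. J. 15 (2015).
\bibitem{JJ} S. U. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).
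\bibitem{JZ} J. Jung and S. Zelditch, \emph{Number of nodal domains of eigenfunctions on non-positively curved surfaces with concave boundary}, Math. Ann. 364 (2016).
\bibitem{NSY} N. Nigam, B. Siudeja and B. Young, \emph{Nearly radial Neumann eigenfunctions on symmetric domains}, arXiv preprint, 2015.
\bibitem{Sa} J. Sahasrabudhe, \emph{Counting zeros of cosine polynomials: on a problem of Littlewood}, Adv. Math. 343 (2019).
\bibitem{SZ} C. D. Sogge and S. Zelditch, \emph{Riemannian manifolds with maximal eigenfunction growth}, Duke Math. J. 114 (2002).
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}
\end{document}
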